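\documentclass[reqno]{amsart}
\usepackage{amssymb,booktabs}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand\theenumi{\roman{enumi}}

\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\renewcommand\P{\mathbf{P}}
\newcommand\GL{\mathbf{GL}}
\newcommand\SL{\mathbf{SL}}
\newcommand\PGL{\mathbf{PGL}}
\newcommand\SU{\mathbf{SU}}
\newcommand\Gm{\mathbf{G}_{\mathrm m}}
\newcommand\D{\mathcal{D}}
\newcommand\X{\mathcal{X}}
\renewcommand\O{\mathcal{O}}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\ind{ind}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\floor[1]{\left\lfloor#1\right\rfloor}
\newcommand\gen[1]{\langle#1\rangle}

\begin{document}

\title[Torsion and common splitting fields]{Torsion and common
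splitting fields of central simple algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16K50 (14M15, 20G15, 57T15)}

\keywords{Brauer group, Severi-Brauer varieties, torsion index}


\begin{abstract}
Let $B$ be a subgroup of the Brauer group of a field, generated by $r$
classes, and suppose that every class in $B$ has index dividing $n$.
The greatest common divisor of the degrees of the fields that split
$B$ obviously divides $n^r$.  We prove that it divides
$\prod_{j=1}^rn/\gcd(n,j)$, and that this bound is attained for all
$n$ and $r$.  The proof is a calculation of Grothendieck's torsion
index for non-simple groups of type A.  It also shows that the order
of the fundamental group of a compact semisimple Lie group divides the
square of its torsion index, and that computing the torsion index is
NP-hard.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

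Let $A_1,A_2,\dots,A_r$ be central simple algebras over a field $F$
and let $B$ be the subgroup of the Brauer group which they generate.
The \emph{index} $\ind(B)$ is the greatest common divisor of the
degrees of the finite extensions of $F$ that split all the algebras at
once.  For $r=1$ this is the Schur index.  In general it divides the
product of the Schur indices, and one expects it to be smaller when
the tensor products of the algebras have small index.  The prototype
is Albert's theorem \cite{albert}: two quaternion algebras whose
tensor product is not a division algebra have a common splitting field
of degree at most $2$.  Risman \cite{risman} extended this to the case
where only one of the two is a quaternion algebra.  The obvious
analogues fail for two algebras of odd prime degree \cite{tw-ramified}
and for three quaternion algebras \cite{peyre}.  In 1999 Karpenko
\cite{karpenko} raised the general question: given bounds on the Schur
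indices of elements of $B$, what can be said about the degrees of
common splitting fields?

In this paper we find the optimal bound on $\ind(B)$ when the Schur
indices are bounded uniformly.  If every element of $B$ has index
dividing $n$, then by Theorem \ref{theorem;main} the index of $B$
divides
$$
D(n,r)=\prod_{j=1}^r\frac n{\gcd(n,j)},
$$
and for all $n$ and $r$ there are examples, in every characteristic,
where the two are equal.  Albert's theorem corresponds to $D(2,2)=2$.
The theorem allows more generally a decreasing sequence of bounds, and
Theorem \ref{theorem;period} gives the optimal bound when the period
is restricted as well.  For an arbitrary collection of bounds, Theorem
\ref{theorem;general} locates the optimum within a factor
$p^{r/(p-1)}$ at each prime $p$.  No efficient exact formula can be
expected in that generality, because by Theorem \ref{theorem;hard} the
problem is NP-hard.  These are results about greatest common divisors.
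They yield for each prime $p$ a splitting field whose degree has the
right $p$-part, but we obtain a single field of degree dividing
$D(n,r)$ only for $n\le3$ (Corollary \ref{corollary;field}).

The optimal bounds are torsion indices of groups of type A, and
Section \ref{section;groups} draws some consequences for Lie groups.
The principal one is Theorem \ref{theorem;fundamental}, a sharp lower
bound for the torsion index of any compact semisimple group in terms
of the order of its fundamental group.

The closest earlier work is \cite{karpenko}.  There Karpenko extends
the Albert-Risman theorem to odd primes, constructs counterexamples to
the naive extension, and reduces the general question to generic
algebras.  The use of zero-cycles on products of Severi-Brauer
varieties for this problem comes from his paper, and our Proposition
\ref{proposition;optimal} is a form of his reduction.  To our
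knowledge the optimal bound has not been computed before for general
$n$ and $r$.  We rely on Grothendieck's theorem on the torsion index
\cite{grothendieck} and on its description by divided differences,
which is due to Demazure \cite{demazure}.  Totaro
\cite{totaro-e8,totaro-spin} computed the torsion index of most simple
groups by pushing characteristic classes forward to a smaller flag
variety and estimating their degrees, and we follow the same plan.
The main new ingredient is the estimate of Proposition
\ref{proposition;estimate}, which does not depend on the number of
simple factors.

\section{Splitting fields and the torsion index}\label{section;torsion}

\subsection*{Severi-Brauer varieties}

In what follows $F$ denotes a field, $\Br(F)$ its Brauer group,
written additively, $p$ a prime, and $v_p$ the $p$-adic valuation.  We
refer to \cite{gille-szamuely} for the basic theory of central simple
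algebras.

Let $(A_i)_{i\in I}$ be a finite family of central simple
$F$-algebras, of degrees $n_i$, and let $B$ be the subgroup of
$\Br(F)$ generated by their classes.  Let $X$ be the product of their
Severi-Brauer varieties.  An extension of $F$ splits $B$ if and only
if $X$ has a point over it, so the degrees of the zero-cycles on $X$
are exactly the multiples of $\ind(B)$.  Taking products of
zero-cycles we see that
\begin{equation}\label{equation;sum}
\ind(B+B')\quad\text{divides}\quad\ind(B)\ind(B')
\end{equation}
for any two finite subgroups.  It follows that the index of a
$p$-group is a power of $p$, and that the $p$-part of $\ind(B)$ is the
index of the $p$-primary component of $B$.

Over an algebraic closure $X$ becomes $\prod_i\P^{n_i-1}$, whose Chow
ring is
$$
H=\Z[x_i\mid i\in I]\big/(x_i^{n_i}\mid i\in I),
$$
where $x_i$ is the hyperplane class of the $i$th factor.  For $u\in H$
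we write $\int u$ for the coefficient of $\prod_ix_i^{n_i-1}$ in $u$.
We call $u$ \emph{rational} if it comes from the Chow ring of $X$.
The rational classes form a graded subring, and $\ind(B)$ divides
$\int u$ whenever $u$ is rational.  Our supply of such classes is the
following standard fact (cf.\ \cite[\S~8]{quillen} and \cite{peyre}).

\begin{lemma}\label{lemma;rational}
Let $\lambda=\sum_i\lambda_ix_i$ with $\lambda_i\in\Z$.  Assume that
the index of $\sum_i\lambda_i[A_i]$ divides $n$.  Then
$\O(\lambda)^{\oplus n}$ descends to a vector bundle on $X$.  Hence
$\binom nc\lambda^c$ is rational for $0\le c\le n$.
\end{lemma}

\begin{proof}
The tautological bundle on the $i$th factor is a module over $A_i$ and
is a form of $\O(-1)^{\oplus n_i}$.  Its dual is a module over the
opposite algebra.  A suitable tensor product of these bundles is a
module over a central simple algebra $A$ of class
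$\pm\sum_i\lambda_i[A_i]$ and is a form of $\O(\lambda)^{\oplus\deg
A}$.  By hypothesis there is an $A$-module of dimension $n\deg A$ over
$F$.  Tensoring with it over $A$ gives a form of $\O(\lambda)^{\oplus
n}$.  Its Chern classes are the classes $\binom nc\lambda^c$.
\end{proof}

\subsection*{The torsion index}

Let $G$ be a split connected reductive group with split maximal torus
$T$ and with $N$ positive roots.  Let $S$ be the symmetric algebra
over $\Z$ of the character group $\X(T)$.  To each element $w$ of the
Weyl group belongs a divided difference operator $\partial_w$ on $S$,
the product of the operators $\alpha^{-1}(1-s_\alpha)$ along a reduced
word for $w$.  For the longest element $w_0$, the integer
$\partial_{w_0}(u)$ is the degree of the characteristic class of $u\in
S^N$ on the flag variety of $G$.  More generally, the push-forward
along a bundle of flag varieties is computed by the operator of the
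longest element of the Weyl group of the fibre.  (See \cite{demazure}
and \cite[\S~1]{holm-sjamaar}.)  The \emph{torsion index} $t(G)$ is
the positive generator of $\partial_{w_0}(S^N)\subseteq\Z$.

This number depends only on the root datum, so it is defined for
compact connected Lie groups as well.  It does not change on passing
to the derived group, because restriction of characters to a maximal
torus of that group is surjective and commutes with divided
differences.

\begin{theorem}[{\cite{grothendieck}; see
\cite[Theorem~1.1]{totaro-spin}}]\label{theorem;grothendieck}
Let $G$ be a split connected reductive group over a field $k$.  There
exist an extension $F$ of $k$ and a $G$-torsor over $F$ such that
$t(G)$ divides the degree of every finite extension of $F$ over which
the torsor is trivial.
\end{theorem}

\subsection*{Index data}

An \emph{index datum} $\D$ consists of a finite abelian group $B$, a
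finite family of generators $(b_i)_{i\in I}$ of $B$, repetitions
allowed, and positive integers $n_i$ with $n_ib_i=0$.  A
\emph{realization} of $\D$ over $F$ is a homomorphism $\phi\colon
B\to\Br(F)$ such that $\ind(\phi(b_i))$ divides $n_i$ for all $i$.
Karpenko's question asks for the best bound on $\ind(\phi(B))$ valid
for all realizations.

We attach a group and a ring to $\D$.  The generators $b_i$ embed the
diagonalizable group scheme $Z$ with character group $B$ in
$\prod_i\mu_{n_i}$.  Put
$$
G(\D)=\Bigl(\prod_{i\in I}\GL(n_i)\Bigr)\Big/Z,\qquad t(\D)=t(G(\D)).
$$
The derived group of $G(\D)$ is $(\prod_i\SL(n_i))/Z$, and every split
semisimple group with all factors of type A is of this form.  Let
$$
\Lambda(\D)=\Bigl\{\,\sum_i\lambda_ix_i\Bigm|\lambda_i\in\Z,\
\sum_i\lambda_ib_i=0\,\Bigr\}.
$$
A \emph{Chern monomial} is a product, possibly empty, of classes
$\binom{n_i}cx_i^c$ with $0<c<n_i$.  Let $R(\D)$ be the subring of $H$
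generated by $\Lambda(\D)$ and the Chern monomials.

\begin{lemma}\label{lemma;ring}
$\int R(\D)=t(\D)\Z$.
\end{lemma}

\begin{proof}
Let $\varepsilon_{i1},\dots,\varepsilon_{in_i}$ be the standard
characters of the diagonal torus of $\GL(n_i)$.  The character group
of the maximal torus of $G(\D)$ consists of the
$\sum\lambda_{il}\varepsilon_{il}$ with $\sum\lambda_{il}b_i=0$.  It
is the direct sum of $\Lambda(\D)$, embedded by
$x_i\mapsto\varepsilon_{i1}$, and the lattice spanned by the roots
$z_{il}=\varepsilon_{i1}-\varepsilon_{il}$ for $l\ge2$.  Thus $S$ is
the polynomial ring in the $z_{il}$ over the symmetric algebra of
$\Lambda(\D)$.

The flag variety of $\GL(n_i)$ is the flag bundle of the tangent
bundle of $\P^{n_i-1}$.  We choose signs so that $\varepsilon_{i1}$
has characteristic class $x_i$, and then the $z_{il}$ give the Chern
roots of this tangent bundle.  The push-forward to $\prod_i\P^{n_i-1}$
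is the longest divided difference operator of the product of symmetric
groups permuting the $z_{il}$.  This operator is linear over the
invariants, takes values in the invariants, and sends
$\prod_{i,l}z_{il}^{n_i-l}$ to $\pm1$.  Its image is therefore the
ring generated by $\Lambda(\D)$ and, for each $i$, the elementary
symmetric polynomials in the $z_{il}$.  These polynomials give the
Chern classes $\binom{n_i}cx_i^c$ of the tangent bundles, so the
characteristic classes push forward onto $R(\D)$.
\end{proof}

The torsion index is the number that Karpenko's question asks for.

\begin{proposition}\label{proposition;optimal}
Let $\D$ be an index datum.
\begin{enumerate}
\item\label{item;bound}
For every realization $\phi$ of $\D$ the index of $\phi(B)$ divides
$t(\D)$.
\item\label{item;attained}
For every field $k$ there is a realization $\phi$ of $\D$ over an
extension of $k$ with $\ind(\phi(B))=t(\D)$.
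\end{enumerate}
\end{proposition}

\begin{proof}
Represent $\phi(b_i)$ by an algebra $A_i$ of degree $n_i$.  By Lemma
\ref{lemma;rational} the generators of $R(\D)$ are rational, so
\eqref{item;bound} follows from Lemma \ref{lemma;ring}.

A $G(\D)$-torsor $E$ over $F$ has a boundary class in the flat
cohomology group $H^2(F,Z)$.  Applying the characters of $Z$ to this
class gives a homomorphism $\phi\colon B\to H^2(F,\Gm)=\Br(F)$.  By
naturality of the boundary map, $\phi(b_i)$ is the class of the
algebra $A_i$ of degree $n_i$ obtained from $E$ by the projection
$G(\D)\to\PGL(n_i)$.  So $\phi$ is a realization.  The quotient of $E$
by a Borel subgroup is the product of the flag varieties of the $A_i$.
Over a field that splits $\phi(B)$ this quotient has a point, so $E$
reduces to the split Borel subgroup and is therefore trivial.  For the
torsor of Theorem \ref{theorem;grothendieck} we conclude that $t(\D)$
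divides $\ind(\phi(B))$, which together with \eqref{item;bound} proves
\eqref{item;attained}.
\end{proof}

We call $\D$ \emph{$p$-primary} if all $n_i$ are powers of $p$.  Any
datum $\D$ has a $p$-primary part $\D_p$, obtained by replacing $B$,
$b_i$ and $n_i$ with their $p$-primary parts.  A realization of $\D$
is the same as a family of realizations of the $\D_p$ over one field,
so the proposition has the following consequence.

\begin{corollary}\label{corollary;primary}
$t(\D)=\prod_pt(\D_p)$, and $t(\D_p)$ is a power of $p$.
\end{corollary}

\section{Divisibility of characteristic numbers}\label{section;divide}

In this section $n_i=p^{m_i}$ for all $i$.  We estimate the numbers
$\int u$ by writing $u$ in coordinates adapted to the lattice
$\Lambda(\D)$.  For $a\in\N^I$ we put $a!=\prod_ia_i!$ and
$x^a=\prod_ix_i^{a_i}$.

\begin{lemma}\label{lemma;transpose}
Let $y_i=\sum_j\gamma_{ij}x_j$ for $i\in I$ be linear forms with
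integer coefficients, and let $a$, $d\in\N^I$.  The coefficient of
$x^d$ in the polynomial $y^a$ is an integer multiple of the rational
number $a!/d!$.
\end{lemma}

\begin{proof}
The coefficient is
$$
\sum_\nu\frac{a!}{\prod_{i,j}\nu_{ij}!}\prod_{i,j}\gamma_{ij}^{\nu_{ij}}
=\frac{a!}{d!}\sum_\nu\prod_j\frac{d_j!}{\prod_i\nu_{ij}!}
\prod_{i,j}\gamma_{ij}^{\nu_{ij}},
$$
where $\nu$ ranges over the matrices of nonnegative integers with row
sums $a_i$ and column sums $d_j$.  The sum on the right is an integer.
\end{proof}

Let $J$ be a subset of $I$.  We say that linear forms $(y_i)_{i\in I}$
are \emph{adapted to $J$} if $y_j=x_j$ for $j\in J$ and
$$
y_i=x_i-\sum_{j\in J,\ n_j\le n_i}\lambda_{ij}x_j
$$
for $i\notin J$, with $\lambda_{ij}\in\Z$.  For $s\ge1$ and $a\in\N^I$
put
$$
I_s=\{\,i\in I\mid m_i\ge s\,\},\qquad r_s=\abs{I_s\cap J},\qquad
a(s)=\sum_{j\in I_s\cap J}a_j.
$$
Notice that the bound in the next result involves only the indices in
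$J$.

\begin{proposition}\label{proposition;estimate}
Assume that the forms $y_i$ are adapted to $J$.  Then for every Chern
monomial $\kappa$ and every $a\in\N^I$
$$
v_p\Bigl(\int\kappa y^a\Bigr)\ge
\sum_{s\ge1}\left(r_s-\floor{\frac{r_s+a(s)}{p^s}}\right).
$$
\end{proposition}

\begin{proof}
We may assume that $\int\kappa y^a\ne0$.  Then $\kappa=Cx^c$ with
$C\in\Z$ and $0\le c_i<n_i$.  Put $\delta_{is}=1$ if $p^s$ does not
divide $c_i$, and $\delta_{is}=0$ otherwise.  Recall that
\begin{equation}\label{equation;binomial}
v_p\binom{p^m}h=m-v_p(h)\qquad\text{for $1\le h\le p^m$}.
\end{equation}
If $c_i>0$, then one of the factors $\binom{n_i}hx_i^h$ of $\kappa$
has $v_p(h)\le v_p(c_i)$, and its coefficient has valuation at least
$m_i-v_p(c_i)=\sum_{s\le m_i}\delta_{is}$.  Hence
$v_p(C)\ge\sum_s\sum_{i\in I_s}\delta_{is}$.

Let $d_i=n_i-1-c_i$.  Then $\int\kappa y^a$ is $C$ times the
coefficient of $x^d$ in $y^a$.  We apply Lemma \ref{lemma;transpose}
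and Legendre's formula $v_p(h!)=\sum_{s\ge1}\floor{h/p^s}$.  Since
$\floor{d_i/p^s}=0$ for $i\notin I_s$, we obtain
\begin{equation}\label{equation;levels}
v_p\Bigl(\int\kappa y^a\Bigr)\ge\sum_{s\ge1}\Delta_s,\quad
\text{where}\quad\Delta_s=\sum_{i\in I_s}
\left(\floor{\frac{a_i}{p^s}}-\floor{\frac{d_i}{p^s}}
+\delta_{is}\right).
\end{equation}

Fix $s$ and put $q=p^s$.  Because the forms are adapted, a variable
with index in $I_s$ occurs only in forms with index in $I_s$.  The
monomial $x^d$ occurs in $y^a$, so
\begin{equation}\label{equation;flow}
\sum_{i\in I_s}d_i\le\sum_{i\in I_s}a_i.
\end{equation}
Let $i\in I_s$, so that $q$ divides $n_i$.  Then
$$
q\bigl(\floor{d_i/q}-\delta_{is}\bigr)\le d_i-q+1.
$$
Indeed, if $\delta_{is}=0$, then $d_i\equiv-1$ modulo $q$ and equality
holds; if $\delta_{is}=1$, the left-hand side is at most $d_i-q$.  For
$i\in I_s\setminus J$ we use $q\floor{a_i/q}\ge a_i-q+1$, and for
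$i\in I_s\cap J$ we use $\floor{a_i/q}\ge0$.  Adding these
inequalities and applying \eqref{equation;flow} gives
\begin{equation}\label{equation;level}
q\Delta_s\ge\sum_{i\in I_s\setminus J}(a_i-q+1)
-\sum_{i\in I_s}(d_i-q+1)\ge(q-1)r_s-a(s).
\end{equation}
As $\Delta_s$ is an integer, $\Delta_s\ge r_s-\floor{(r_s+a(s))/q}$.
\end{proof}

For use in Section \ref{section;groups} we note that the first
inequality in \eqref{equation;level} is strict unless
\begin{equation}\label{equation;equality}
c_i\equiv0\ \text{for all $i\in I_s$}\quad\text{and}\quad
a_i\equiv-1\ \text{for all $i\in I_s\setminus J$}\pmod q.
\end{equation}

The obvious way to split a group of Brauer classes is to split a set
of generators one at a time.  For a $p$-primary datum $\D$ let $P(\D)$
be the least value of $\prod_{j\in J}n_j$ over all subsets $J$ such
that $(b_j)_{j\in J}$ generates $B$.  Our estimate shows that little
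can be gained over this method, however many bounds are imposed.

\begin{theorem}\label{theorem;general}
Let $\D$ be a $p$-primary index datum and let $r$ be the dimension of
$B/pB$.  Then $t(\D)=P(\D)/p^g$ for an integer $g$ satisfying
$$
0\le g\le\min\left\{\frac r{p-1},\,\frac{v_p(P(\D))}p\right\}.
$$
\end{theorem}

\begin{proof}
By \eqref{equation;sum} and Proposition
\ref{proposition;optimal}\eqref{item;attained}, $t(\D)$ divides
$P(\D)$.  A family generates $B$ if and only if it spans $B/pB$, so
the minimum $P(\D)$ is attained by a set $J$ that indexes a basis of
$B/pB$.  We have $v_p(P(\D))=\sum_sr_s$ and $r_s\le r$.  For $i\notin
J$ write $b_i\equiv\sum_{j\in J}\lambda_{ij}b_j$ modulo $pB$ with
$0\le\lambda_{ij}<p$.  If $\lambda_{ij}\ne0$, exchanging $j$ for $i$
gives another basis, so $n_j\le n_i$ by minimality.  Thus the forms
$y_i=x_i-\sum_j\lambda_{ij}x_j$ for $i\notin J$ and $y_j=x_j$ for
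$j\in J$ are adapted to $J$.

The lattice $\Lambda(\D)$ is contained in the span of the $py_j$ for
$j\in J$ and the $y_i$ for $i\notin J$.  Hence $R(\D)$ is contained in
the span of the classes $p^A\kappa y^a$, where $A=\sum_{j\in J}a_j$.
Since $a(s)\le A$ and $\sum_{s\ge1}p^{-s}\le1$, Proposition
\ref{proposition;estimate} gives
$$
v_p\Bigl(\int p^A\kappa y^a\Bigr)\ge
A+\sum_s\left(r_s-\frac{r_s+a(s)}{p^s}\right)
\ge v_p(P(\D))-\sum_s\frac{r_s}{p^s}.
$$
By Lemma \ref{lemma;ring}, $g\le\sum_sr_s/p^s$, and this implies both
upper bounds.
\end{proof}

\section{Subgroups of bounded index}\label{section;bounded}

We now construct zero-cycles that match the estimate of the previous
section.  They use only the generators and the sums of consecutive
generators.

\begin{lemma}\label{lemma;chain}
Let $\alpha_1,\dots,\alpha_r\in\Br(F)$ be annihilated by a positive
integer $\ell$.  Assume that $\ind(\alpha_j)$ divides $n_j$ for all
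$j$ and that $\ind(\alpha_j+\alpha_{j+1})$ divides $n_j$ for $j<r$.
Let $0<h_1<\dots<h_r$ be integers with $h_j\le n_j$.  Then the index
of $\gen{\alpha_1,\dots,\alpha_r}$ divides
$$
\ell^{h_r-r}\prod_{j=1}^r\binom{n_j}{h_j}.
$$
\end{lemma}

\begin{proof}
Represent $\alpha_j$ by an algebra of degree $n_j$ and put $h_0=0$.
By Lemma \ref{lemma;rational} the class
$$
u=\binom{n_r}{h_r}x_r^{n_r-h_r}
\prod_{j=1}^r(\ell x_j)^{h_j-h_{j-1}-1}
\prod_{j=1}^{r-1}(x_j+x_{j+1})^{n_j}
$$
is rational.  Comparing the exponents of $x_1,x_2,\dots$ in turn, we
find that there is exactly one way to obtain $\prod_jx_j^{n_j-1}$,
namely by taking the term $x_j^{n_j-h_j}x_{j+1}^{h_j}$ from the $j$th
factor of the last product.  So $\int u$ is the stated number.
\end{proof}

The next theorem is our main result.  The bound $D(n,r)$ of the
introduction is the case where all $n_j$ are equal.

\begin{theorem}\label{theorem;main}
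Let $n_1,n_2,\dots,n_r$ be positive integers, each divisible by the
next, and put
$$
D=\prod_{j=1}^r\frac{n_j}{\gcd(n_j,j)}.
$$
\begin{enumerate}
\item\label{item;upper}
Let $\alpha_1,\dots,\alpha_r\in\Br(F)$.  Assume that $\ind(\alpha_j)$
divides $n_j$ for all $j$ and that $\ind(\alpha_j+\alpha_{j+1})$
divides $n_j$ for $j<r$.  Then the index of
$\gen{\alpha_1,\dots,\alpha_r}$ divides $D$.
\item\label{item;lower}
Over a suitable extension of any given field there exist classes
$\alpha_1,\dots,\alpha_r$ such that, for each $j$, every element of
$\gen{\alpha_j,\dots,\alpha_r}$ has index dividing $n_j$, and such
that the index of $\gen{\alpha_1,\dots,\alpha_r}$ is equal to $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
To prove \eqref{item;upper} we may pass to $p$-primary components and
assume that $n_j=p^{m_j}$.  If $r\le n_r$, the result follows from
Lemma \ref{lemma;chain} with $h_j=j$ and from
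\eqref{equation;binomial}.  If $r>n_r$, let $r'$ be the largest
multiple of $n_r$ less than $r$.  By induction the first $r'$ classes
generate a group of index dividing $\prod_{j\le r'}n_j/\gcd(n_j,j)$.
By the case already treated, the others generate a group of index
dividing $\prod_{j>r'}n_j/\gcd(n_j,j-r')$.  For $r'<j\le r$ we have
$\gcd(n_j,j-r')=\gcd(n_j,j)$.  Indeed, either $j-r'<n_r$, in which
case $v_p(j-r')=v_p(j)$, or $j=r=r'+n_r$, in which case both sides are
$n_r$.  Now \eqref{item;upper} follows from \eqref{equation;sum}.

To prove \eqref{item;lower}, let $B=\bigoplus_j\Z/n_j\Z$ with standard
generators $b_1,\dots,b_r$.  Let $I$ be the disjoint union of
$J=\{1,\dots,r\}$ and the set of pairs $i=(j,b)$ with
$b\in\gen{b_j,\dots,b_r}$.  For such a pair put $b_i=b$ and $n_i=n_j$.
This defines an index datum $\D$.  In view of \eqref{item;upper},
Proposition \ref{proposition;optimal}\eqref{item;attained} and
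Corollary \ref{corollary;primary}, it suffices to show that
$v_p(t(\D_p))\ge v_p(D)$ for every $p$.

Put $m_j=v_p(n_j)$.  For $i=(j,b)$ write $b=\sum_{l\ge
j}\lambda_{il}b_l$ and put $y_i=x_i-\sum_{l\ge j}\lambda_{il}x_l$.
Together with $y_j=x_j$ for $j\in J$, these forms are adapted to $J$
for the datum $\D_p$.  The lattice $\Lambda(\D_p)$ is spanned by the
$p^{m_j}y_j$ for $j\in J$ and the $y_i$ for $i\notin J$.  So $R(\D_p)$
is spanned by the classes $p^M\kappa y^a$ with $M=\sum_{j\in
J}m_ja_j=\sum_sa(s)$.  By Proposition \ref{proposition;estimate},
$$
v_p\Bigl(\int p^M\kappa y^a\Bigr)\ge
\sum_s\left(a(s)+r_s-\floor{\frac{r_s+a(s)}{p^s}}\right)
\ge\sum_s\left(r_s-\floor{\frac{r_s}{p^s}}\right).
$$
Since $I_s\cap J=\{1,\dots,r_s\}$, the last sum counts the pairs
$(j,s)$ such that $1\le s\le m_j$ and $p^s$ does not divide $j$.  It
is therefore equal to $v_p(D)$, and Lemma \ref{lemma;ring} completes
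the proof.
\end{proof}

\begin{example}\label{example;prime}
Let $n_j=p$ for all $j$.  Then $D=p^{r-\floor{r/p}}$.  Thus for fewer
than $p$ algebras of degree $p$, the hypothesis that all tensor
products have index at most $p$ gives no improvement on the trivial
bound.  For $p$ algebras it gives one factor of $p$.  Moreover, the
index of a finite subgroup of a Brauer group is not bounded in terms
of the indices of its elements.
\end{example}

\subsection*{Bounded period}

In the proof of Theorem \ref{theorem;main}\eqref{item;lower} the
period of $\alpha_j$ was allowed to be as large as $n_j$.  A smaller
period can lower the bound.  By primary decomposition it is enough to
treat one prime at a time.

\begin{theorem}\label{theorem;period}
Let $1\le e\le m$ and $r\ge1$, and put
$$
f=\min_{A\in\N}\left(rm+eA-\sum_{s=1}^m\floor{\frac{r+A}{p^s}}\right).
$$
Let $B$ be a subgroup of $\Br(F)$ generated by $r$ elements.  Assume
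that every element of $B$ has period dividing $p^e$ and index dividing
$p^m$.  Then $\ind(B)$ divides $p^f$.  Over a suitable extension of
any given field there is such a subgroup with $\ind(B)=p^f$.
\end{theorem}

\begin{proof}
Put $n=p^m$ and $g(L)=\sum_{s=1}^m\floor{L/p^s}=\sum_{h=1}^L
\min\{m,v_p(h)\}$.  Since $g(L)\le L(1-1/n)$, the function $eL-g(L)$
attains a minimum on the integers $L\ge r$.  Let $L=r+A$ be the
smallest integer at which it does, and put $L'=\floor{L/p}$.  We have
$g(L)-g(L')\le L'\le e(L-L')$, so $L'<r$ by the choice of $L$.  Hence
there is a subset $Q$ of $\{1,\dots,L\}$ with $r$ elements which
contains all multiples of $p$ in that range.  Label the generators of
$B$ by $Q$.

Cut $\{1,\dots,L\}$ into consecutive intervals of length $n$, the last
one possibly shorter.  For each interval that meets $Q$, apply Lemma
\ref{lemma;chain} to the generators with labels in that interval,
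taking $\ell=p^e$ and letting the $h_j$ be their positions in the
interval.  The exponent of $\ell$ is at most the number of points of
the interval outside $Q$.  By \eqref{equation;binomial}, the binomial
coefficient belonging to the label $h$ has valuation
$m-\min\{m,v_p(h)\}$.  From \eqref{equation;sum} we get
$v_p(\ind(B))\le eA+rm-g(L)=f$.

For the second statement let $\D$ consist of the group $(\Z/p^e\Z)^r$,
the family of all its elements, and the bounds $n_i=n$.  Let $J$ index
the standard generators.  Expressing the other elements in terms of
these gives adapted forms $y_i$, and $R(\D)$ is spanned by the classes
$p^{eA}\kappa y^a$, where now $A=\sum_{j\in J}a_j$.  For $s\le m$ we
have $r_s=r$ and $a(s)=A$, and for $s>m$ both vanish.  Proposition
\ref{proposition;estimate} and Lemma \ref{lemma;ring} give
$v_p(t(\D))\ge f$.  Now apply Proposition
\ref{proposition;optimal}\eqref{item;attained}.
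\end{proof}

\begin{corollary}\label{corollary;two}
Let $n=2^m\ge2$.  For subgroups with $r$ generators whose elements
have period dividing $2$ and index dividing $n$, the optimal bound on
the index is $(n/2)^r\,2^{\lceil r/n\rceil}$.
\end{corollary}

\begin{proof}
For $p=2$ the number $L-g(L)$ is $\floor{L/n}$ plus the sum of the
binary digits of the remainder of $L$ modulo $n$.  Its minimum over
$L\ge r$ is $\lceil r/n\rceil$, so $f=rm-r+\lceil r/n\rceil$.
\end{proof}

The table lists the optimal bounds for some small values of the index,
the period and the number of generators.
$$
\begin{tabular}{@{}ccrrrrrr@{}}
\toprule
index&period&$r=1$&$2$&$3$&$4$&$5$&$6$\\
\midrule
$2$&$2$&$2$&$2$&$4$&$4$&$8$&$8$\\
$3$&$3$&$3$&$9$&$9$&$27$&$81$&$81$\\
$4$&$2$&$4$&$8$&$16$&$32$&$128$&$256$\\
$4$&$4$&$4$&$8$&$32$&$32$&$128$&$256$\\
$5$&$5$&$5$&$25$&$125$&$625$&$625$&$3125$\\
$8$&$2$&$8$&$32$&$128$&$512$&$2048$&$8192$\\
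$8$&$8$&$8$&$32$&$256$&$512$&$4096$&$16384$\\
\bottomrule
\end{tabular}
$$
In the first two rows a single splitting field suffices.

\begin{corollary}\label{corollary;field}
Let $n=2$ or $3$.  Assume that $B\subseteq\Br(F)$ has $r$ generators
and that all its elements have index dividing $n$.  Then $B$ is split
by an extension of degree dividing $D(n,r)$.
\end{corollary}

\begin{proof}
We may assume that $F$ is infinite and $B\ne0$.  First let $r=n$.  The
class $u$ in the proof of Lemma \ref{lemma;chain}, with $h_j=j$, is
the top Chern class of a form of $\bigoplus_{j<n}
\O(x_j+x_{j+1})^{\oplus n}$.  This bundle is generated by its global
sections and has rank $\dim X$.  So a general section vanishes on a
finite scheme, of degree $2$ if $n=2$ and of degree $9$ if $n=3$.
Every closed point of $X$ has degree divisible by $n$, so some point
of this scheme has degree dividing $2$, resp.\ $9$.  For general $r$,
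split the generators $n$ at a time and the remaining ones singly.
\end{proof}

\section{Semisimple groups}\label{section;groups}

Grothendieck's theorem has so far served to carry information from
groups to algebras.  In this section we return to the groups
themselves.  Every prime that divides the order of the fundamental
group divides the torsion index (see \cite{demazure}), and the next
theorem gives the sharp quantitative form of this fact.

\begin{theorem}\label{theorem;fundamental}
Let $K$ be a compact connected semisimple Lie group.  Then
$$
v_p(t(K))\ge\frac{p-1}p\,v_p\bigl(\abs{\pi_1(K)}\bigr)
$$
for every prime $p$.  In particular, $\abs{\pi_1(K)}$ divides
$t(K)^2$.  For every $p$ there are groups $K$ for which both sides of
the inequality are equal and nonzero.
\end{theorem}

\begin{proof}
First let $K=(\prod_i\SU(n_i))/C$ with $C$ central.  Let $\D$ consist
of the character group $B$ of $C$, the characters $b_i$ by which $C$
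acts in the standard representations, and the $n_i$.  Then
$t(K)=t(\D)$.  Since $n_ib_i=0$, we have $v_p(P(\D_p))\ge
v_p(\abs B)$, so the inequality follows from Corollary
\ref{corollary;primary} and Theorem \ref{theorem;general}.  Equality
holds for the datum underlying Example \ref{example;prime} when $p$
divides $r$.

In general write $K=\tilde K/C$ with $\tilde K$ simply connected.  We
delete one node from each component of the Dynkin diagram not of type
A.  In the numbering of \cite[Planches II--IX]{bourbaki}, this is node
$l-1$ for $\mathrm B_l$; the even one of $l-1$ and $l$ for $\mathrm
C_l$; the even one of $l-3$ and $l-2$ for $\mathrm D_l$; node $4$ for
$\mathrm E_6$, $\mathrm E_7$ and $\mathrm E_8$; and node $2$ for
$\mathrm F_4$ and $\mathrm G_2$.  In each case the corresponding
fundamental weight lies in the root lattice, and all components of the
remaining diagram are of type A.

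The remaining diagram defines a simply connected semisimple subgroup
$\tilde L$ of $\tilde K$, whose maximal torus is the common kernel of
the deleted fundamental weights.  These weights are trivial on the
centre of $\tilde K$, so $\tilde L$ contains $C$.  Thus $L=\tilde L/C$
is a group of the kind already treated, with $\pi_1(L)\cong\pi_1(K)$.
Let $w_L$ be the longest element of its Weyl group and write
$w_0=w_Lw$.  The lengths add, so
$\partial_{w_0}=\partial_{w_L}\partial_w$.  The operator
$\partial_{w_L}$ commutes with restriction to the maximal torus of
$L$.  Hence every value of $\partial_{w_0}$ on $S^N$ is a multiple of
$t(L)$.  So $t(L)$ divides $t(K)$, and the inequality for $K$ follows
from the one for $L$.
\end{proof}

The number $P(\D)$ in Theorem \ref{theorem;general} is found by the
greedy algorithm.  The correction $p^g$ is a different matter.  Let
$\Gamma$ be a finite simple graph with vertex set $J$ of cardinality
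$r$.  Define a datum $\D_\Gamma$ by taking $B=(\Z/3\Z)^J$, the
standard generator $b_j$ for each vertex $j$, the element
$b_i=b_j+b_l$ for each edge $i=\{j,l\}$, and all bounds equal to $3$.

\begin{theorem}\label{theorem;hard}
We have $v_3(t(\D_\Gamma))=2r/3$ if and only if the vertices of
$\Gamma$ can be covered by disjoint paths with three vertices each.
Hence it is NP-hard to compute the torsion index of $\SU(3)^k/C$,
given generators of the central subgroup $C$.
\end{theorem}

\begin{proof}
Theorem \ref{theorem;general} gives $v_3(t(\D_\Gamma))\ge2r/3$.  In
any realization the three vertices of a path generate a group of index
dividing $9$, by Theorem \ref{theorem;main}\eqref{item;upper}.  So if
a covering exists, equality follows from \eqref{equation;sum} and
Proposition \ref{proposition;optimal}\eqref{item;attained}.

Conversely, assume that equality holds.  Put $y_j=x_j$ for a vertex
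$j$ and $y_i=x_i-x_j-x_l$ for an edge $i=\{j,l\}$.  These forms are
adapted to $J$, and $R(\D_\Gamma)$ is spanned by the classes
$3^{a(1)}\kappa y^a$.  By Lemma \ref{lemma;ring} one of these classes
has degree of valuation $2r/3$.  For this class
\eqref{equation;levels} and \eqref{equation;level} give
$$
2r\ge3a(1)+3\Delta_1\ge2r+2a(1).
$$
Hence $a(1)=0$ and \eqref{equation;equality} holds.  This means that
$\kappa=1$ and that $a_i=2+3f_i$ with $f_i\in\N$ for each edge $i$.
The variable $x_i$ of an edge occurs only in $y_i$, so the monomial
$\prod_{j\in J}x_j^2$ must occur in
$$
\prod_{i=\{j,l\}}(x_j+x_l)^{3f_i}.
$$
Consider a connected component, with $\nu$ vertices, of the spanning
subgraph formed by the edges with $f_i>0$.  Summing over the edges of
this component we have $2\nu=3\sum f_i\ge3(\nu-1)$, which forces
$\nu=3$.  A connected graph on three vertices contains a path through
all three, so we have found a covering.

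The existence of such a covering is an NP-complete problem
\cite{kirkpatrick-hell}.  The subgroup $C$ belonging to $\D_\Gamma$ is
read off from the incidence matrix of $\Gamma$, and the last statement
follows.
\end{proof}

Let $G$ be a reductive group over an algebraically closed field $k$ of
characteristic $0$.  The index of a $G$-torsor is the greatest common
divisor of the degrees of the finite extensions that trivialize it.
Ofek, Reichstein and Scavia \cite{ofek} define $t_2(G)$ to be the
least common multiple of the indices of the $G$-torsors over the
iterated Laurent series fields $k(\!(t_1)\!)\cdots(\!(t_l)\!)$.  This
is the part of the torsion index that is detected by finite abelian
subgroups.  They show that $t_2=60$ for $\mathrm E_8$, whereas
$t=2880$ by \cite{totaro-e8}.  For non-simple groups there is no bound
on $t$ in terms of $t_2$.

\begin{proposition}\label{proposition;laurent}
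Let $\D$ consist of the group $(\Z/p\Z)^r$, the family of all its
elements, and the bounds $n_i=p$.  Let $G=G(\D)$.  Then
$t(G)=p^{r-\floor{r/p}}$, while $t_2(G)$ divides $p^2$.
\end{proposition}

\begin{proof}
The value of $t(G)$ follows from Proposition \ref{proposition;optimal}
and Theorem \ref{theorem;main}.  Let $F$ be an iterated Laurent series
field over $k$ and let $V=F^\times/F^{\times p}$.  Symbols identify
$\bigwedge^2V$ with the $p$-torsion of $\Br(F)$, and a bivector of
rank $2h$ has index $p^h$ (see \cite{tw-book}).  As in the proof of
Proposition \ref{proposition;optimal}, a $G$-torsor over $F$ gives a
realization $\phi$, and becomes trivial over any field that splits
$\phi(B)$.  The subspace $\phi(B)$ of $\bigwedge^2V$ consists of
decomposable bivectors.  Any two of the corresponding planes in $V$
intersect nontrivially, so either all of them contain a common line or
all lie in a subspace of dimension $3$.  In the first case one $p$th
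root splits $\phi(B)$, and in the second case two suffice.
\end{proof}

\end{document}
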